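\documentclass[a4paper]{amsart}
\usepackage[a4paper,top=3cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ee}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Few-distance sets in high dimension]{On the maximum cardinality of few-distance sets in Euclidean space of high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An $s$-distance set in $\R^d$ has at most $\binom{d+s}{s}$ points by a theorem of Bannai, Bannai, Stanton and Blokhuis. When $s$ is much larger than $d$, this is roughly the square of the size of the best known examples. We prove that the maximum cardinality is $((\pi e+o(1))s/d)^{d/2}$ when $s/d\to\infty$ and $s=d^{1+o(1)}$. Thus the Erd\H os distinct distances problem has a sharp asymptotic answer in this range, and lattice points in a ball are asymptotically optimal among all point sets. The proof has three parts: (i) a polynomial method bounds the ratio of the largest to the smallest distance; (ii) a variational argument shows that the distances fill a set of large measure; (iii) a Fourier argument shows that they are dense in this set. For sets with integral squared distances we also find the exact exponential growth rate for every fixed ratio $s/d$.
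\end{abstract}
\maketitle

\section{Introduction}

For finite sets $X,Y\subset\R^d$, write $A(X,Y)$ for the set of nonzero distances between a point of $X$ and a point of $Y$. We call $X$ an \emph{$s$-distance set} if $|A(X,X)|\le s$, and we denote the largest cardinality of such a set by $M(d,s)$. The $0/1$ vectors of weight $s$ in $\R^{d+1}$, and the bound of Bannai, Bannai and Stanton \cite{BBS} and Blokhuis \cite{Blo}, give
\begin{equation}\label{bbs}
\binom{d+1}{s}\le M(d,s)\le\binom{d+s}{s}.
\end{equation}

For fixed $s$ the two sides are asymptotically equal, and research has concentrated on exact values. Lison\v ek \cite{Lis} attained the upper bound for $(d,s)=(8,2)$. Bannai, Bannai, Lee, Xiang and Yu \cite{BBLXY} showed that no other two-distance set arises from a coherent configuration of type $(2,2;3)$ in the way his does. The value of $M(d,2)$ is now known for $d\le 23$ \cite{Bu,LY}.

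For fixed $d$, finding $M(d,s)$ is the distinct distances problem of Erd\H os \cite{Erd}. After the work of Solymosi and Vu \cite{SV}, Guth and Katz \cite{GK}, and Tidor, Yu and Zakharov \cite{TYZ}, it was shown in \cite{OAI} that $n$ points in $\R^d$, $d\ge3$, determine at least $c_dn^{2/d}$ distances. These results concern the order of magnitude and do not identify the best constant.

We let $d$ and $s$ grow together. If $s/d\to\infty$, the upper bound in \eqref{bbs} is $((e+o(1))s/d)^d$. The standard construction is much smaller.

\begin{example}\label{ex}
The integer vectors with even coordinate sum form a lattice of covolume $2$. By averaging, some ball of radius $\sqrt{s/2}$ contains a number of lattice points at least half its volume. Their squared distances belong to $\{2,4,\dots,2s\}$. Hence $M(d,s)\ge((\pi e-o(1))s/d)^{d/2}$ as $d\to\infty$.
\end{example}

We prove that this example has the right exponent and the right constant. Nothing is assumed about the points or the values of the distances.

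\begin{theorem}[Main result]\label{main}
Let $d\to\infty$, and suppose that $s/d\to\infty$ and $s=d^{1+o(1)}$. Then
\[
M(d,s)=\Big((\pi e+o(1))\,\frac sd\Big)^{d/2}.
\]
Equivalently, if $n^{1/d}\to\infty$ and $n^{1/d}=d^{o(1)}$, then the minimum number of distinct distances among $n$ points of $\R^d$ is
\[
(1+o(1))\,\frac{d}{\pi e}\,n^{2/d}.
\]
\end{theorem}

The ratio $s/d$ may grow arbitrarily slowly. So for a fixed ratio $\sigma=s/d$, the upper and lower limits of $M(d,s)^{1/d}$ are both asymptotic to $\sqrt{\pi e\sigma}$ as $\sigma\to\infty$.

In Lison\v ek's set, in the lower bound of \eqref{bbs} and in Example \ref{ex}, the squared distances lie in $\{2,4,\dots,2s\}$. For this class we can treat every $\sigma$. Put
\[
\psi(z)=\sum_{k\ge0}z^{k(k+1)/2}=1+z+z^3+z^6+\cdots .
\]

\begin{theorem}\label{integral}
Let $0<z<1$.
\begin{enumerate}
\item Let $X$ be a subset of an integral lattice in $\R^d$, and let $f:X\to\R$ satisfy $\|x-y\|^2\le f(x)+f(y)$ for all $x,y\in X$. Then
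\[
\sum_{x\in X}z^{f(x)}\le\psi(z)^d .
\]
Equality holds for $X=\Z^d$ and $f(x)=\sum_ix_i(2x_i-1)$.
\item Let $L(d,s)$ be the largest size of a set in $\R^d$ with squared distances in $\{2,4,\dots,2s\}$. Then $L(d,s)\le z^{-s}\psi(z)^d$ for all $d$ and $s$, and for every $\sigma>0$,
\[
\lim_{d\to\infty}L(d,\lfloor\sigma d\rfloor)^{1/d}=\min_{0<z<1}z^{-\sigma}\psi(z).
\]
\end{enumerate}
\end{theorem}

The function $\psi$ already appears, as a count of integer vectors of small diameter, in Naslund's work on chromatic numbers \cite{Nas}. Our contribution in Theorem \ref{integral} is the upper bound. Regev and Stephens-Davidowitz \cite{RSD} used the polynomial method for the related problem of counting short vectors in integral lattices. For arbitrary distances we do not obtain the exact growth rate at fixed $\sigma$, and our results say nothing new for fixed $s$.

Section 2 contains two lemmas on concentration. In Section 3 we find a large subset whose distances have ratio $O(\sqrt{s/d})$, using Ruzsa's covering argument \cite{Ruz}. In Section 4 we prove an isodiametric inequality for the measure of a distance set. It is in the spirit of Frankl and R\"odl \cite{FR}, and its proof was suggested by Eldan's stochastic localization \cite{Eld}. In Section 5 we show that two dense sets have dense mutual distances, with the help of classical arguments of Ingham \cite{Ing} and Landau \cite{Lan}. Theorem \ref{main} is proved in Section 6. Section 7, which is independent of Sections 2--6, proves Theorem \ref{integral}.

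\section{Preliminaries}

\subsection{Notation}
In Sections 2--6 the dimension $d$ tends to infinity along a sequence, $s=\sigma d$, $\sigma\to\infty$ and $\sigma=d^{o(1)}$. All assertions there are made for sufficiently large $d$. A positive quantity is \emph{tame} if its logarithm is $o(\log d)$. The letters $c,C$ denote positive absolute constants that may change from line to line.

The closed ball with center $x$ and radius $r$ is $B(x,r)$. The unit ball has volume $v_d$, where $v_d^{2/d}=(2\pi e+o(1))/d$. A set is \emph{$r$-separated} if its distances are at least $r$. Its \emph{spread} is its diameter divided by its smallest distance; a single point has spread $1$.

We use three elementary facts. A $1$-separated subset of a ball of radius $R$ has at most $(2R+1)^d$ points. By averaging over centers, a finite set $Y$ in a ball of radius $R$ satisfies
\begin{equation}\label{average}
\max_x|Y\cap B(x,r)|\ge\Big(\frac r{R+r}\Big)^d|Y|.
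\end{equation}
Finally, the space of polynomials of degree at most $k$ on $\R^d$ has dimension
\begin{equation}\label{binom}
\binom{d+k}{k}=\sum_j\binom dj\binom kj\le\sum_j\frac{(dk)^j}{j!^2}\le e^{2\sqrt{dk}}.
\end{equation}

\subsection{Concentrated subsets}
Put $\delta=d^{-1/8}$.

\begin{lemma}\label{conc}
Let $Y$ be a nonempty finite set in a ball of radius $r$. There is a ball $B(o,\rho)$ with $\rho\le r$ such that $Y'=Y\cap B(o,\rho)$ has at least $e^{-\sqrt d}|Y|$ points and the following property. For a uniform random $y\in Y'$ and any unit vector $u$, each of the events
\[
\|y-o\|^2\le\rho^2-\delta^2r^2,\qquad \langle y-o,u\rangle\ge\delta r
\]
has probability at most $\exp(-d^{1/4})$.
\end{lemma}

\begin{proof}
Choose the ball to maximize $|Y\cap B(o,\rho)|\exp(-\sqrt d\,\rho^2/r^2)$. Comparison with the given ball yields $\rho\le r$ and the bound on $|Y'|$. Each event confines $y$ to a ball of squared radius $\rho^2-\delta^2r^2$, centered at $o$ or at $o+\delta ru$. By maximality its probability is at most $\exp(-\sqrt d\,\delta^2)$.
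\end{proof}

\begin{lemma}\label{simplices}
Let $\beta\le1$, $\omega$ and the integer $J$ be tame, with $\omega=o(\beta)$. Let $P$ have diameter $1$, spread at most $200$ and at least $e^{\beta d}$ points. Then there are at least $c\beta/\omega$ disjoint intervals $[K-2\omega,K+2\omega]$, for each of which $P$ contains $J$ distinct points with all squared distances in $[K-\omega,K+\omega]$.
\end{lemma}

\begin{proof}
Put $\tau=10^3\sqrt\omega$, so that $d^{-1/2}\le\tau\le1/2$. In this range a uniform unit vector $u$ satisfies $u_1\ge\tau$ with probability at least $e^{-C\tau^2d}$. If $\|y\|\le\rho$ and $\langle y,u\rangle\ge\tau\|y\|$, then
\[
\|y-\tau\rho u\|^2\le\|y\|^2-2\tau^2\rho\|y\|+\tau^2\rho^2\le(1-\tau^2)\rho^2.
\]
So every finite set in a ball of radius $\rho$ has a fraction $e^{-C\tau^2d}$ of its points in a ball of radius $\rho\sqrt{1-\tau^2}$.

Starting from $P$, alternate Lemma \ref{conc} with this observation. We obtain sets $Y_1\supset Y_2\supset\cdots$ as in Lemma \ref{conc}, with radii satisfying $\rho_{i+1}^2\le(1-\tau^2)\rho_i^2$. Each round keeps a fraction $e^{-C\omega d}$ of the points. For the first $c\beta/\omega$ rounds at least two points remain, so $\rho_i\ge1/400$. The numbers $K_i=2\rho_i^2$ therefore differ by more than $4\omega$. With probability $1-O(J^2\exp(-d^{1/4}))$, any two of $J$ independent uniform points of $Y_i$ have squared distance $K_i+O(\delta)$. Since $\delta=o(\omega)$, the lemma follows.
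\end{proof}

\section{Ratio of the largest to the smallest distance}

A few-distance set may have structure on many scales. This section shows that a large part of it does not.

\begin{theorem}\label{spread}
For each fixed $\eta\in(0,1)$ there is $C_\eta\ge1$ such that every $s$-distance set $X\subset\R^d$ has a subset with at least $e^{-3\eta d}|X|$ points and spread at most $C_\eta\sqrt\sigma$.
\end{theorem}

We call a set \emph{spherical} if it lies on a sphere, and we then put the origin at the center. Distances then determine inner products.

\subsection{Subsets of bounded spread}

\begin{lemma}\label{remove}
Suppose that every subset of a finite set $Y$ with all distances in $[r/3,6r]$ has at most $\Delta$ points. Then some subset with at least $|Y|/\Delta$ points has no distance in $[r,2r)$.
\end{lemma}

\begin{proof}
Take a maximal $r/3$-separated subset $Z$, and assign each point of $Y$ to a point of $Z$ at distance less than $r/3$. Join two points of $Z$ if their distance is at most $3r$. Closed neighborhoods in this graph have at most $\Delta$ points, so it has a proper coloring with at most $\Delta$ colors. Keep the points of $Y$ assigned to the most popular color. Their distances are less than $2r/3$ or greater than $7r/3$.
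\end{proof}

\begin{lemma}\label{onescale}
Let $Y$ be a spherical $s$-distance set whose subsets of spread at most $100$ have at most $\Delta$ points. For an integer $t\ge1$ put $D=\binom{d+2t}{2t}$. Then $|Y|\le sD^2\Delta^{s/t+1}$.
\end{lemma}

\begin{proof}
At most $s/t$ intervals $[2^k,2^{k+1})$ contain more than $t$ distances. By Lemma \ref{remove} there is $Y_1\subset Y$ with $|Y_1|\ge\Delta^{-s/t}|Y|$ having at most $t$ distances in every interval of this form. We may assume $|Y_1|\ge D$.

For $y\in Y_1$, the least $r$ with $|Y_1\cap B(y,r)|\ge D$ is one of the $s$ distances. So it has a common value $r$ on a set $Y_2$ with $|Y_2|\ge|Y_1|/s$. Let $Z$ be a maximal $8r$-separated subset of $Y_2$. An $r$-separated subset of $Y_2$ in a ball of radius $8r$ has at most $\Delta$ points, and an open ball of radius $r$ about a point of $Y_2$ contains fewer than $D$ points of $Y_1$. Hence $|Y_2|\le\Delta D|Z|$. It remains to show that $|Z|\le D$.

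For $z\in Z$ put $Y_z=Y_1\cap B(z,r)$. Polynomials of degree less than $2t$ do not give all functions on $Y_z$. The space of functions given by polynomials of degree at most $k$ grows strictly with $k$ until it is everything. Thus some real function $f_z$ on $Y_z$ is orthogonal to all polynomials of degree less than $2t$, while
\[
T_z=\sum_{x\in Y_z}f_z(x)\,x^{\otimes2t}\ne0.
\]
For $z\ne z'$ the distances in $A(Y_z,Y_{z'})$ have ratio at most $5/3$, so there are at most $2t$ of them. Take a monic polynomial $F$ of degree $2t$ vanishing at the corresponding inner products. Then
\[
\langle T_z,T_{z'}\rangle=\sum_{x,x'}f_z(x)f_{z'}(x')F(\langle x,x'\rangle)=0.
\]
So the $T_z$ are nonzero orthogonal symmetric tensors, and $|Z|\le D$.
\end{proof}

Put $\beta_j=\eta/(4(j+1)^2)$ and $j_0=\lceil25\sqrt\sigma/\eta\rceil$. The numbers $\beta_j$ with $0\le j\le j_0$ are tame.

\begin{lemma}\label{scales}
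Let $Y$ be a spherical $s$-distance set with $|Y|\ge e^{\eta d}$.
\begin{enumerate}
\item If $\diam Y<r$, then for some $j\le j_0$ there is a subset with at least $e^{\beta_jd}$ points, spread at most $100$ and diameter at most $3\cdot2^{-j}r$.
\item If $Y$ is $r$-separated, then for some $j\le j_0$ there is a $(2^jr/3)$-separated subset with at least $e^{\beta_jd}$ points and spread at most $100$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that no $j<j_0$ works. Apply Lemma \ref{remove} for $j=0,\dots,j_0-1$, to the intervals $[2^{-j-1}r,2^{-j}r)$ in case (1) and $[2^jr,2^{j+1}r)$ in case (2). Step $j$ loses a factor at most $e^{\beta_jd}$. As $\sum_j\beta_j<\eta/2$, at least $e^{\eta d/2}$ points remain. They have diameter less than $2^{-j_0}r$ in case (1), and are $2^{j_0}r$-separated in case (2).

Apply Lemma \ref{onescale} to these points with $t=\lfloor\eta^2d/400\rfloor$. By \eqref{binom}, $sD^2\le e^{0.3\eta d}$, and $s/t+1\le500\sigma/\eta^2$. So some subset of spread at most $100$ has at least $\exp(\eta^3d/(2500\sigma))\ge e^{\beta_{j_0}d}$ points.
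\end{proof}

\subsection{Distances between such subsets}

\begin{lemma}\label{cross}
Let $\beta\le1$ be tame and $J=\lceil100/\beta^2\rceil$. Let $Y_1,\dots,Y_J$ be disjoint subsets of a spherical $s$-distance set, each with at least $e^{\beta d}$ points and spread at most $100$. Then $|A(Y_i,Y_j)|>10^{-4}\beta^4d$ for some $i\ne j$.
\end{lemma}

\begin{proof}
Suppose that all these numbers are at most $t=\lfloor10^{-4}\beta^4d\rfloor$. Fix $y_i\in Y_i$, and put $\hat x=(x-y_i)/\diam Y_i$ for $x\in Y_i$. The sets $\hat Y_i$ are $1/100$-separated subsets of the unit ball. Consider the sumsets
\[
W_j=B(0,1/500)+\hat Y_1+\dots+\hat Y_j .
\]
We have $\vol W_J/\vol W_0\le(500J+1)^d\le e^{\beta Jd/2}$. Hence $\vol W_j\le e^{\beta d/2}\vol W_{j-1}$ for some $j\ge1$.

Take a maximal set of points $a\in\hat Y_j$ with disjoint translates $a+W_{j-1}$. It has at most $e^{\beta d/2}$ elements, and the sets $a+W_{j-1}-W_{j-1}$ cover $\hat Y_j$. So there are $a\in\hat Y_j$ and $Y\subset Y_j$, with $|Y|\ge e^{\beta d/2}/(s+1)$, such that $\hat Y\subset a+W_{j-1}-W_{j-1}$ and $\|\hat x-a\|$ is constant on $Y$.

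Fix $y\in Y$. There is a linear combination $w$ of at most $2J$ points $b\in Y_1\cup\dots\cup Y_{j-1}$ such that $\|\hat y-a-w\|\le2/500$. Every other $x\in Y$ has $\|\hat x-a-w\|\ge3/500$. On $Y$, the quantity $\|\hat x-a-w\|$ is determined by the inner products $\langle x,b\rangle$. Thus these inner products distinguish $y$ from all other points of $Y$. Each of them takes at most $t$ values on $Y$. A product of Lagrange polynomials, of total degree at most $2Jt$, therefore restricts to the indicator function of $y$. As $y$ was arbitrary, \eqref{binom} gives $|Y|\le e^{2\sqrt{2Jtd}}\le e^{\beta d/3}$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{spread}}

\begin{proof}[Proof of Theorem \ref{spread}]
We may assume $|X|>e^{3\eta d}$. A sphere centered at a point of $X$ contains a subset $X_1$ with $|X_1|\ge(|X|-1)/s$. The least $r$ with $|X_1\cap B(x,r)|\ge e^{\eta d}$ has a common value on a set $X_2\subset X_1$ with $|X_2|\ge|X_1|/s$. Put $R=C'\sqrt\sigma\,r$, where $C'\ge1$ will depend only on $\eta$. Let $Z$ be a maximal $R$-separated subset of $X_2$.

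If $|Z|<e^{\eta d}$, some ball of radius $R$ contains $e^{-\eta d}|X_2|$ points of $X_2$. A maximal $r$-separated subset of these has at least $e^{-2\eta d}|X_2|\ge e^{-3\eta d}|X|$ points and spread at most $2C'\sqrt\sigma$, as required.

Suppose that $|Z|\ge e^{\eta d}$. Lemma \ref{scales}(2) gives $k\le j_0$ and a $(2^kR/3)$-separated set $Z_1\subset Z$ with at least $e^{\beta_kd}$ points and spread at most $100$. For each $z\in Z_1$ apply Lemma \ref{scales}(1) to $X_1\cap B(z,r)$, with $3r$ in place of $r$. The same index $j$ occurs for at least $e^{\beta_kd/2}$ points $z$. For each of them we have a set of diameter at most $r_j=9\cdot2^{-j}r$, to which we apply Lemma \ref{conc}. This produces a set $Y_z$ of spread at most $100$ with at least $e^{\beta_jd-\sqrt d}$ points, and a center $o_z$ with $\|o_z-z\|\le10r$. The sets $Y_z$ are disjoint. Their centers have spread at most $200$ and diameter $L\ge2^kR/4$.

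Put $\beta=\beta_j/2$, $J=\lceil100/\beta^2\rceil$ and $\omega=c_0\beta^4\beta_k/\sigma$, where $c_0$ is a small absolute constant. Lemma \ref{simplices}, applied to the centers scaled by $1/L$, gives at least $c\sigma/(c_0\beta^4)$ disjoint intervals $L^2[K-2\omega,K+2\omega]$. One of them, say $I$, contains at most $10^{-4}\beta^4d$ squared distances of $X$. Let $o_1,\dots,o_J$ be the centers that belong to $I$, and $Y_1,\dots,Y_J$ their sets. Delete from $Y_i$ the points $y$ with $|\langle y-o_i,o_i-o_l\rangle|\ge\delta r_jL$ for some $l$. By Lemma \ref{conc} at least half of $Y_i$ remains, which is at least $e^{\beta d}$ points. For remaining points $y\in Y_i$ and $y'\in Y_l$,
\[
\big|\,\|y-y'\|^2-\|o_i-o_l\|^2\big|\le4\delta r_jL+4r_j^2 .
\]
Here $r_j/L\le36\cdot2^{-j-k}/(C'\sqrt\sigma)$. Since $4^{-j-k}\beta_j^{-4}\beta_k^{-1}$ is bounded in terms of $\eta$, we can choose $C'$ so that $4r_j^2\le\omega L^2/2$ whatever $j$ and $k$ are. Also $4\delta r_jL\le\omega L^2/2$, because $\omega$ is tame. So all squared distances between different sets $Y_i$ lie in $I$. This contradicts Lemma \ref{cross}.
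\end{proof}

\section{Measure of the set of distances}

The squared distances in a ball of radius $p$ fill an interval of length $4p^2$. We show that measures which are nowhere denser than the uniform measure on this ball cannot do better.

\begin{theorem}\label{measure}
Let $r\le p\le R$ be tame, with $p\to\infty$ and $rR=o(p^2)$. Let $\mu,\nu$ be finitely supported probability measures on a ball of radius $R$, each giving mass at most $(r/p)^d$ to every ball of radius $r$. Let $\mathcal D$ be the set of real numbers within distance $1$ of some $\|x-y\|^2$, with $x$ in the support of $\mu$ and $y$ in the support of $\nu$. Then $\mathcal D$ has Lebesgue measure at least $(4-o(1))p^2$.
\end{theorem}

\subsection{A variational problem}
For probability densities $\varphi,\chi$ with respect to $\mu,\nu$, put
\[
K(\varphi,\chi)=\iint\|x-y\|^2\varphi(x)\chi(y)\,d\mu(x)\,d\nu(y).
\]
We write $K(x,\chi)$ and $K(\varphi,y)$ when only one variable is integrated. Let $\alpha=d^{-1/2}$. For $h\ge0$ put $\theta=e^{-\alpha dh}$, and for $\iota=\pm1$ define
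\[
V_\iota(h)=\max_{\varphi,\chi}\big(\iota K(\varphi,\chi)-\Pi\big),\qquad
\Pi=\theta\Big(\int\varphi^{1+\alpha}d\mu+\int\chi^{1+\alpha}d\nu\Big).
\]
The function $V_\iota$ is nondecreasing. It is convex in $\theta$, hence locally Lipschitz in $h$. Moreover
\begin{equation}\label{start}
V_\iota(h)\ge\iota K(1,1)-2,
\end{equation}
so its total increase is at most $T=4R^2+2$. From now on $(\varphi,\chi)$ is a maximizer for the given $h$ and $\iota$, and $\Pi$ is evaluated there. Keeping this pair fixed while $h$ varies gives a function that touches $V_\iota$ from below. Hence
\begin{equation}\label{envelope}
V_\iota'(h)=\alpha d\,\Pi\qquad\text{for almost every }h.
\end{equation}

The first-order condition gives a number $k_0$ such that
\begin{equation}\label{first}
\iota K(x,\chi)-(1+\alpha)\theta\varphi(x)^\alpha\le k_0,\quad\text{with equality if }\varphi(x)>0.
\end{equation}
Comparing with a point where $\varphi\le1$, we get $\theta\varphi^\alpha\le T$. That is,
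\begin{equation}\label{sup}
\max\varphi\le(T^\alpha e^h)^d.
\end{equation}
The same statements hold for $\chi$.

Let $f,g$ have integral zero and vanish outside the supports of $\varphi,\chi$. The second-order condition for $(\varphi+tf,\chi\pm tg)$ at $t=0$ is
\begin{equation}\label{second}
4\Big|\Big\langle\int xf\,d\mu,\int yg\,d\nu\Big\rangle\Big|
\le\alpha(1+\alpha)\theta\Big(\int f^2\varphi^{\alpha-1}d\mu+\int g^2\chi^{\alpha-1}d\nu\Big).
\end{equation}

\begin{lemma}\label{speed}
Fix $H>0$. Then $V_\iota'(h)\ge(4-o(1))p^2e^{-2h}$, uniformly for almost all $h\in[0,H]$.
\end{lemma}

\begin{proof}
Put $Z=\int\varphi^{1-\alpha}d\mu$ and $\varphi_1=\varphi^{1-\alpha}/Z$, and define $\chi_1$ likewise. By the Cauchy--Schwarz inequality,
\[
1/Z\le\int\varphi^{1+\alpha}d\mu\le\max\varphi^\alpha .
\]
Hence $\varphi_1\le\max\varphi$. By \eqref{sup}, $\varphi_1\mu$ and $\chi_1\nu$ give mass at most $(r/q)^d$ to each ball of radius $r$, where $q=pe^{-h}T^{-\alpha}=(1-o(1))pe^{-h}$. Let $\Sigma_1,\Sigma_2$ be their covariance matrices.

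Convolve each of these measures with the uniform distribution on $B(0,r)$. The result has density at most $1/(v_dq^d)$ and covariance $\Sigma_i'=\Sigma_i+r^2I/(d+2)$. A Gaussian maximizes differential entropy for given covariance, so
\[
(\det\Sigma_i')^{1/d}\ge\frac{v_d^{2/d}q^2}{2\pi e}=(1-o(1))\frac{q^2}d .
\]
By the inequality of arithmetic and geometric means, $d\tr(\Sigma_1'\Sigma_2')\ge(1-o(1))q^4$. Let $\lambda$ be the operator norm of $\Sigma_1^{1/2}\Sigma_2^{1/2}$. Since $\tr\Sigma_i\le R^2$,
\[
d^2\lambda^2\ge d\tr(\Sigma_1\Sigma_2)\ge(1-o(1))q^4-2r^2R^2-r^4=(1-o(1))q^4.
\]

For every unit vector $u$ there is an affine function $F$, of mean zero and variance at most one under $\varphi_1\mu$, such that $f=\varphi_1F$ satisfies $\int xf\,d\mu=\Sigma_1^{1/2}u$. Then
\[
\int f^2\varphi^{\alpha-1}d\mu\le1/Z\le\int\varphi^{1+\alpha}d\mu.
\]
Choose $g$ in the same way from a second unit vector. Now \eqref{second} gives $4\lambda\le\alpha(1+\alpha)\Pi$, and the lemma follows from \eqref{envelope}.
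\end{proof}

\begin{lemma}\label{attained}
If $\Pi\le d^{-1/4}$, then $\iota V_\iota(h)\in\mathcal D$.
\end{lemma}

\begin{proof}
Let $x,y$ be independent with laws $\varphi\mu,\chi\nu$, means $\bar x,\bar y$ and covariance matrices $\Gamma_1,\Gamma_2$. We have
\[
\|x-y\|^2=K(x,\chi)+K(\varphi,y)-K(\varphi,\chi)-2\langle x-\bar x,y-\bar y\rangle .
\]
By \eqref{first}, $\mathbb E|\iota K(x,\chi)-k_0|\le2\Pi$. Hence $\mathbb E|K(x,\chi)-K(\varphi,\chi)|\le4\Pi$, and likewise for $y$.

Use \eqref{second} with $f=\varphi\langle x-\bar x,u\rangle$ and $g=\chi\langle y-\bar y,u'\rangle$, where $u,u'$ are unit vectors. This gives $\|\Gamma_1\Gamma_2\|\le2\alpha R^2$. The singular values of $\Gamma_1^{1/2}\Gamma_2^{1/2}$ are therefore at most $\sqrt{2\alpha}\,R$, and their sum is at most $(\tr\Gamma_1\tr\Gamma_2)^{1/2}\le R^2$. So
\[
\mathbb E\langle x-\bar x,y-\bar y\rangle^2=\tr(\Gamma_1\Gamma_2)\le\sqrt{2\alpha}\,R^3=o(1).
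\]
Thus some pair satisfies $\|x-y\|^2=K(\varphi,\chi)+o(1)=\iota V_\iota(h)+o(1)$, uniformly in $h$.
\end{proof}

\subsection{Proof of Theorem \ref{measure}}

\begin{proof}[Proof of Theorem \ref{measure}]
Fix $H$, and let $E_\iota$ be the set of $h\in(0,H)$ at which $V_\iota'(h)$ exists and is at most $d^{1/4}$. Its complement in $(0,H)$ has measure at most $Td^{-1/4}=o(1)$. By \eqref{envelope} and Lemma \ref{attained}, $\iota V_\iota(E_\iota)\subset\mathcal D$. Since $V_\iota$ is monotone and absolutely continuous, Lemma \ref{speed} shows that this image has measure
\[
\int_{E_\iota}V_\iota'(h)\,dh\ge(2-o(1))(1-e^{-2H})p^2 .
\]
By \eqref{start}, the images for the two signs overlap in measure at most $4$. As $H$ is arbitrary, the theorem follows.
\end{proof}

\section{Distances between two dense sets}

If all inner products between two lattices lie in $\varrho^{-1}\Z$, then the product of their densities is at most $\varrho^d$. We extend this to arbitrary separated sets, and replace $\varrho^{-1}\Z$ by an arbitrary set of density at most $\varrho$.

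Call $T\subset\R$ \emph{$(\varrho,\ell,Q)$-sparse} if it lies in a half-open interval of length $\ell$, each of whose $Q$ equal parts contains at most $\varrho\ell/Q$ elements of $T$.

\begin{theorem}\label{dual}
Fix $0<\eps<1$, $\Lambda\ge1$, $b\ge\Lambda/\eps$ and $\kappa\ge1$. There are $Q$ and $a_0\ge1$ such that the following holds for each fixed $a\ge a_0$. Let $d/\Lambda\le\varrho\le\Lambda d$, and let $T$ be $(\varrho,\kappa a,Q)$-sparse. Let $Y,Z$ be $1$-separated subsets of balls of radii $a,b$, with $\frac12\|y-z\|^2\in T$ for all $y\in Y$ and $z\in Z$. Then
\[
(|Y||Z|)^{1/d}\le(1+2\eps)^4\,\frac{2\pi e}{d}\,ab\varrho .
\]
\end{theorem}

\subsection{Two lemmas on exponential sums}
Put $\ee(t)=\exp(2\pi it)$.

\begin{lemma}\label{annihilator}
Let $T$ be $(\varrho,\ell,Q)$-sparse with $Q\ge4$. There are finitely many frequencies $\tau_j\in(\eps\varrho,(1+\eps)\varrho]$ and coefficients $c_j$ such that $\sum_jc_j\ee(\tau_jt)=1$ for $t\in T$, and
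\[
\sum_j|c_j|\le\Gamma:=(\varrho\ell+1)^2\exp\big(C\varrho\ell\,Q^{-1/2}\log Q\big).
\]
\end{lemma}

\begin{proof}
Enlarge $T$ so that each part contains exactly $n=\lfloor\varrho\ell/Q\rfloor$ points, and put
\[
F(w)=\prod_{t'\in T}\big(1-w\,\ee(-t'/\ell)\big).
\]
To bound $F$ at $w=\ee(t/\ell)$, work modulo $\ell$. Number the parts cyclically by integers $k$ with $|k|\le Q/2$, so that $t$ lies in part $0$. A point in part $k\ne0$ contributes a factor at most $2(1+1/|k|)\sin(\pi|k|/Q)$. Since $\prod_{k=1}^{Q-1}2\sin(\pi k/Q)=Q$, one point from each part contributes at most $2Q^3$ in total. Hence $|F|\le(2Q^3)^n$ on the unit disc.

The function $n\log(2Q^3)-\log|F|$ is nonnegative and harmonic in the open disc, and $F(0)=1$. Harnack's inequality gives $|1/F|\le\exp(2\sqrt Q\,n\log(2Q^3))$ on the circle $|w|=1-Q^{-1/2}$. Let $G$ be the Taylor polynomial of $1/F$ of degree $m=\lfloor\eps\varrho\ell\rfloor$. By Cauchy's estimate its coefficients are at most $\exp(C\varrho\ell\,Q^{-1/2}\log Q)$. Now write
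\[
F(w)G(w)=1-\sum_{m<j\le m+nQ}c_jw^j,
\]
and take $\tau_j=j/\ell$. Each $|c_j|$ is at most the maximum of $|FG|$ on the unit circle, which gives the bound.
\end{proof}

Let $G_\beta(\zeta)=\beta^{-d/2}\exp(-\pi\|\zeta\|^2/\beta)$. This probability density has Fourier transform $\exp(-\pi\beta\|x\|^2)$, and
\begin{equation}\label{gauss}
G_\beta(\zeta)=2^{d/2}\exp\big(-\pi\|\zeta\|^2/(2\beta)\big)\,G_{2\beta}(\zeta).
\end{equation}

\begin{lemma}\label{ingham}
Let $Y$ be finite and $1$-separated, and let $g(\zeta)=\sum_{y\in Y}f(y)\ee(\langle\zeta,y\rangle)$. Then
\[
\int_{\|\zeta\|\le d}|g|^2\ge\tfrac14d^{d/2}\|f\|_2^2 .
\]
\end{lemma}

\begin{proof}
We have $\int|g|^2G_\beta=\sum_{y,y'}f(y)\overline{f(y')}\exp(-\pi\beta\|y-y'\|^2)$. For $\beta\ge d$, the off-diagonal row sums of this matrix are at most $\sum_{k\ge1}(2k+3)^de^{-\pi dk^2}=o(1)$. So the integral is $(1+o(1))\|f\|_2^2$ for $\beta=d$ and for $\beta=2d$. By \eqref{gauss}, $G_d\le(\sqrt2e^{-\pi/2})^dG_{2d}$ on $\|\zeta\|\ge d$, and $\sqrt2e^{-\pi/2}<1$. Hence this region contributes $o(\|f\|_2^2)$ to $\int|g|^2G_d$. Finally, $G_d\le d^{-d/2}$.
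\end{proof}

\subsection{Proof of Theorem \ref{dual}}

\begin{proof}[Proof of Theorem \ref{dual}]
Assume that $Y,Z$ are nonempty and $Y\subset B(0,a)$. Put $\ell=\kappa a$ and $\gamma=\eps^2/(4\Lambda^2)$.

\emph{Step 1: a small Voronoi cell.} Intersect the Voronoi cell of each $z\in Z$ with $B(z,\Lambda)$. These sets have disjoint interiors and lie in a ball of radius $(1+\eps)b$. Let $z_0$ have the one of least volume, and put
\[
V=\big\{\zeta:\ \|\zeta\|\le d,\ \ 2\langle\zeta,u\rangle\le(1+2\eps)\varrho\|u\|^2\text{ for all }u\in Z-z_0\big\}.
\]
Then $z_0+V/((1+2\eps)\varrho)$ lies in the truncated cell of $z_0$, so
\begin{equation}\label{volV}
\vol V\le v_d\big((1+2\eps)(1+\eps)b\varrho\big)^d/|Z| .
\end{equation}
The set $V$ is convex. It contains $B(0,d/(2\Lambda))$ because $Z$ is $1$-separated.

Choose $Y'\subset Y$ with $|Y'|\ge|Y|/(\varrho\ell)$ on which $\|y-z_0\|$ is constant. Consider all sums
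\[
g(\zeta)=\sum_{y\in Y'}f(y)\,\ee(\langle\zeta,y\rangle).
\]

\emph{Step 2: no such sum is very small on $V$.} For $u\in Z-z_0$, the numbers $-\langle y,u\rangle$ with $y\in Y'$ lie in a translate of $T$. Lemma \ref{annihilator} gives the recurrence
\begin{equation}\label{recurrence}
g(\zeta)=\sum_jc_j\,g(\zeta-\tau_ju),\qquad\sum_j|c_j|\le\Gamma ,
\end{equation}
with coefficients depending on $u$. If $\|\zeta\|\le d$ and $\zeta\notin V$, then $2\langle\zeta,u\rangle>(1+2\eps)\varrho\|u\|^2$ for some $u$. For this $u$ and every $j$,
\[
\|\zeta-\tau_ju\|^2\le\|\zeta\|^2-\tau_j\eps\varrho\|u\|^2\le\|\zeta\|^2-\eps^2\varrho^2 .
\]
Let $E(t)$ be the $L^2$ norm of $g$ on $\{\|\zeta\|^2\le t\}$. Splitting the complement of $V$ according to $u$ and using \eqref{recurrence}, we find
\[
E(t)\le\|g\|_{L^2(V)}+|Z|\,\Gamma\,E(t-\eps^2\varrho^2)\qquad(t\le d^2).
\]
After $m=\lceil\Lambda^2/\eps^2\rceil$ iterations this gives $E(d^2)\le(2|Z|\Gamma)^m\|g\|_{L^2(V)}$. Moreover
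\[
m\log(2|Z|\Gamma)\le m\big(1+\log(3b)+C\Lambda\kappa a\,Q^{-1/2}\log Q\big)d\le\gamma ad/10
\]
if $Q$ and $a_0$ are large enough. By Lemma \ref{ingham},
\begin{equation}\label{lowerV}
\|g\|_{L^2(V)}^2\ge\tfrac14e^{-\gamma ad/5}d^{d/2}\|f\|_2^2 .
\end{equation}

\emph{Step 3: counting dimensions.} Put $r=\eps d/(2\Lambda)$, $V_1=V+B(0,r)$ and $V_2=V+B(0,2r)$. By convexity, $V_2\subset(1+2\eps)V$. Let $k=1_{V_1}*G_{d/a}$. By \eqref{gauss}, the mass of $G_{d/a}$ outside $B(0,r)$ is at most $2^{d/2}e^{-\pi\gamma ad/2}\le e^{-\gamma ad}$ for large $a_0$. So $k\ge1/2$ on $V$ and $k\le e^{-\gamma ad}$ outside $V_2$, while $\int k=\vol V_1$. Also $|\hat k(x)|\le e^{-\gamma ad}|\widehat{1_{V_1}}(x)|$ for $\|x\|\ge\eps a$.

The Fourier transform of $gk$ is $\sum_yf(y)\hat k(x-y)$. It follows that both
\[
\int_{\zeta\notin V_2}|gk|^2\qquad\text{and}\qquad\int_{\|x\|>(1+\eps)a}|\widehat{gk}|^2
\]
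are at most
\[
e^{-\gamma ad}\|f\|_1^2\vol V_1\le e^{-\gamma ad}(3a)^d(Cd)^{d/2}\|f\|_2^2\le e^{-\gamma ad/2}d^{d/2}\|f\|_2^2,
\]
again for large $a_0$. By \eqref{lowerV} this is $o(\|gk\|_2^2)$, uniformly in $f$.

Let $\mathcal T$ be the operator on $L^2(\R^d)$ that restricts to $V_2$, takes the Fourier transform, and restricts to $B(0,(1+\eps)a)$. We have shown that $\|\mathcal T(gk)\|_2^2\ge\frac12\|gk\|_2^2$ on a space of dimension $|Y'|$. The squared Hilbert--Schmidt norm of $\mathcal T$ is the product of the volumes of the two sets. Therefore
\[
|Y'|\le2v_d\big((1+\eps)(1+2\eps)a\big)^d\vol V.
\]
Together with \eqref{volV}, this proves the theorem.
\end{proof}

\section{Proof of main Theorem}

\begin{proof}[Proof of Theorem \ref{main}]
The lower bound on $M(d,s)$ is Example \ref{ex}, and the two formulations are equivalent by monotonicity. For the upper bound fix $0<\eps<1/10$. By Theorem \ref{spread} with $\eta=\eps$, it suffices to prove
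\begin{equation}\label{goal}
|X|^{2/d}\le(1+o(1))(1+2\eps)^5\pi e\sigma
\end{equation}
for a $1$-separated $s$-distance set $X$ of diameter at most $R=C_\eps\sqrt\sigma$. We may assume $|X|^{2/d}\ge\sigma$.

\emph{Step 1: cells of equal density.} Put $r_*=\sigma^{1/4}$. Partition $X$ into cells by repeatedly removing a largest subset that lies in a ball of radius $r_*$. Group the cells by size into dyadic classes, and let $X'$ be the union of the class with the most points. Since $|X|\le(2R+1)^d$, we have $|X'|=e^{-o(d)}|X|$. Let $n$ be the size of the first cell of this class. Every cell of the class has between $n/2$ and $n$ points, and every ball of radius $r_*$ contains at most $n$ points of $X'$.

Define $\lambda$ and $p$ by
\[
n=(r_*/\lambda)^d,\qquad p=\lambda|X|^{1/d}.
\]
Separation gives $\lambda\ge1/3$, and \eqref{average} gives $\lambda|X'|^{1/d}\le R+r_*$. Thus $\sqrt\sigma/3\le p\le2R$. The number of cells in $X'$ is at least $((1-o(1))p/r_*)^d$.

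Put $\varrho_0=s/(2p^2)$, $\varrho=(1+2\eps)\varrho_0$ and
\[
\Lambda=8C_\eps^2,\qquad b=\Lambda/\eps,\qquad\kappa=2000\,C_\eps^2b/\eps .
\]
Then $d/\Lambda\le\varrho\le\Lambda d$. Let $Q$ and $a_0$ be given by Theorem \ref{dual}. They depend only on $\eps$.

\emph{Step 2: a scale at which the distances are evenly spread.} Let $S=\{t^2/2:t\in A(X,X)\}$. An interval of \emph{level} $j$ is one of the form $[k\ell_j,(k+1)\ell_j)$, where $k\in\Z$ and $\ell_j=\kappa a_0Q^j$. We use the levels $0\le j\le j_1$, with $j_1$ depending only on $\eps$ and chosen below. Consider only intervals inside the union $I_0$ of the intervals of level $j_1$ that meet $[-1,20R^2]$. Its length is $|I_0|\le21R^2\le189C_\eps^2p^2$.

Put $D(I)=|S\cap I|/(\varrho_0|I|)$. Call $I$ \emph{heavy} if $D(I)>1+\eps$. At each level the heavy intervals have total length at most
\[
2p^2/(1+\eps)\le(2-1.8\eps)p^2.
\]
Call $I$ \emph{irregular} if it is not heavy but one of its $Q$ parts $I'$ has $D(I')>1+2\eps$. Let $\mathcal E_j=\sum_I|I|e^{-D(I)}$, summed over level $j$. The number $D(I)$ is the average of $D(I')$ over the parts of $I$. By strict convexity, $\mathcal E_{j-1}-\mathcal E_j$ is at least $c\eps^2/Q$ times the total length of the irregular intervals of level $j$. Since $0\le\mathcal E_j\le|I_0|$, a large enough $j_1$ gives a level $j\ge1$ at which this length is at most $\eps p^2/2$.

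Fix this level and put $a=a_0Q^j$, so that $\ell_j=\kappa a$. Note that $a$ takes only finitely many values as $d$ varies. The points within $2ab$ of an endpoint of their interval have measure at most $(4b/\kappa)|I_0|\le\eps p^2/2$. Call $t\in I_0$ \emph{good} if its interval $I$ of level $j$ is neither heavy nor irregular, and $t$ is more than $2ab$ from both endpoints. In that case $S\cap I$ is $(\varrho,\kappa a,Q)$-sparse. We have shown that
\begin{equation}\label{bad}
\text{the points of $I_0$ that are not good have measure at most }(2-0.8\eps)p^2 .
\end{equation}

\emph{Step 3: two cells at a good distance.} Apply \eqref{average} and then Lemma \ref{conc} to the $i$th cell of $X'$, once with radius $a$ and once with radius $b$. We obtain subsets $Y_i\subset B(y_i,\rho_i)$ and $Z_i\subset B(z_i,\rho_i')$ as in that lemma, with $\rho_i\le a$, $\rho_i'\le b$ and
\begin{equation}\label{sizes}
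|Y_i|^{1/d}\ge(1-o(1))a/\lambda,\qquad|Z_i|^{1/d}\ge(1-o(1))b/\lambda .
\end{equation}
Keep the cells with the most popular pair $(\lfloor\rho_i^2\rfloor,\lfloor\rho_i'^2\rfloor)$. They form a fraction bounded away from zero. Let $w$ be half the sum of this pair, and let $\mu,\nu$ be the laws of $y_i,z_i$ for a uniformly chosen kept cell. Both are supported in one ball of radius $2R$.

Put $r=\sigma^{1/3}$. If $y_i$ or $z_i$ lies in $B(x,r)$, then the $i$th cell lies in $B(x,r+3r_*)$. By \eqref{average} this ball contains at most $n((r+4r_*)/r_*)^d$ points of $X'$, and hence at most $((1+o(1))r/r_*)^d$ cells. So $\mu$ and $\nu$ satisfy the hypothesis of Theorem \ref{measure}, with $(1-o(1))p$ in place of $p$ and $2R$ in place of $R$. It follows that the points within $1/2$ of a number $\frac12\|y_i-z_l\|^2+w$ have measure at least $(2-o(1))p^2$. They lie in $I_0$, so by \eqref{bad} one of them is good. Fix such a point $t$, its interval $I$, and the indices $i,l$.

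By Lemma \ref{conc}, after deleting at most half of $Y_i$ we have
\[
\|y-y_i\|^2=\rho_i^2+o(1),\qquad|\langle y-y_i,y_i-z_l\rangle|\le4\delta aR=o(1)\qquad(y\in Y_i).
\]
The same holds for $Z_l$, and \eqref{sizes} remains valid. Expanding the square gives, for $y\in Y_i$ and $z\in Z_l$,
\[
\tfrac12\|y-z\|^2=\tfrac12\|y_i-z_l\|^2+\tfrac12(\rho_i^2+\rho_l'^2)-\langle y-y_i,z-z_l\rangle+o(1).
\]
This is within $ab+2<2ab$ of $t$. So it lies in the interior of $I$. In particular it is nonzero, and it belongs to $S\cap I$. Theorem \ref{dual} and \eqref{sizes} now give
\[
(1-o(1))\frac{ab}{\lambda^2}\le(1+2\eps)^4\,\frac{2\pi e}{d}\,ab\varrho=(1+2\eps)^5\,\frac{\pi e\sigma\,ab}{p^2}.
\]
Since $p^2/\lambda^2=|X|^{2/d}$, this is \eqref{goal}.
\end{proof}

\section{Integral squared distances}

In this section $d$ and $s$ are arbitrary. The proof of \eqref{bbs} attaches one polynomial to each point. We attach a whole space of polynomials to each point, as in the fractional Haemers bound \cite{BC}. The choice of spaces was suggested by the untwisted and twisted Fock spaces of a lattice \cite{FLM}. We use Gauss's identity
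\[
\psi(z)=\frac{O(z)}{E(z)},\qquad O(z)=\prod_{j\ge1}\frac1{1-z^{2j-1}},\qquad E(z)=\prod_{j\ge1}\frac1{1-z^{2j}} .
\]

\begin{proposition}\label{rank}
Let $s\ge0$, and let $X\subset\R^d$ have all squared distances in $\{2,4,\dots,2s\}$. Then $|X|\le z^{-s}\psi(z)^d(1-z)^{-2}$ for $0<z<1$.
\end{proposition}

\begin{proof}
Fix an integer $W\ge0$. Take vector variables $\xi_m,\eta_m\in\R^d$ for $1\le m\le W$, and give their coordinates weight $m$. The number $e_W$ of monomials in $\xi$ of weight $W$ is the coefficient of $z^{2W}$ in $E(z)^d$. Put $q_0(v)=-\log v$ and $q_m(v)=(1-v^m)/m$ for $m\ge1$. For $x,y\in X$ define
\[
\Phi_{x,y}=v^{\|x-y\|^2/2}\exp\Big(\sum_{m,n}q_{m+n}(v)\langle\xi_m,\eta_n\rangle+\sum_mq_m(v)\langle x-y,\eta_m-\xi_m\rangle\Big).
\]
Let $N(v)$ be the square matrix of order $|X|e_W$ whose entry at $((x,\xi^\alpha),(y,\eta^\beta))$ is the coefficient of $\xi^\alpha\eta^\beta$ in $\Phi_{x,y}$. Here both monomials have weight $W$. The entries are polynomials in $v$ of degree at most $k=s+2W$.

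The matrix $N(0)$ is block diagonal. Each block is a principal submatrix of the coefficient matrix of $\exp\sum_{m,n}\langle\xi_m,\eta_n\rangle/(m+n)$. That matrix is positive definite in each degree, because the Cauchy matrix $(1/(m+n))$ is positive definite. So $N(0)$ has rank $|X|e_W$.

We bound this rank by expanding at $v=1$. Put $w=1-v$, $P(t)=x+\sum_m\xi_mt^m$ and $P'(t)=y+\sum_m\eta_mt^m$. Then
\[
\Phi_{x,y}=\phi(x,\xi)\,\phi(y,\eta)\exp\int_0^w\langle P(1-u),P'(1-u)\rangle\frac{du}{1-u},
\]
where $\phi(x,\xi)=\exp(-q_0\|x\|^2/2-\sum_mq_m\langle x,\xi_m\rangle)$. For $0\le i,j\le W$ write
\[
\int_0^w\frac{u^{i+j}}{1-u}\,du=w^{i+j+1}h_{ij}(w).
\]
The matrix $h(0)$ is the positive definite Hilbert matrix. So $h=U^{\mathsf T}U$ with $U$ upper triangular over $\R[[w]]$. Write $P(1-u)=\sum_iP_iu^i$ and $a_j(P)=\sum_{i\ge j}U_{ji}w^{i-j}P_i$. The integral in the exponent equals
\[
\sum_{j=0}^Ww^{2j+1}\langle a_j(P),a_j(P')\rangle .
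\]
Expanding the exponential, we obtain
\[
N(1-w)=\sum_\gamma w^{\langle\gamma\rangle}\,b_\gamma(w)\,b_\gamma(w)^{\mathsf T},\qquad\langle\gamma\rangle=\sum_j(2j+1)|\gamma_j| .
\]
Here $\gamma=(\gamma_0,\dots,\gamma_W)$ runs over tuples of multi-indices in $\Z_{\ge0}^d$, and the $b_\gamma$ are column vectors over $\R[[w]]$.

Since $N$ has degree at most $k$, the matrix $N(0)$ is the sum of the coefficients of $1,w,\dots,w^k$ in this series. The columns of the contribution of $\gamma$ lie in the span of the first $k+1-\langle\gamma\rangle$ coefficients of $b_\gamma$. Therefore
\[
|X|\,e_W\le\sum_{\langle\gamma\rangle\le k}(k+1-\langle\gamma\rangle)\le[z^{s+2W}]\,\frac{O(z)^d}{(1-z)^2},
\]
where $[z^k]$ denotes the coefficient of $z^k$. Multiply by $z^{s+2W}$ and sum over $W$. This gives $|X|z^sE(z)^d\le O(z)^d(1-z)^{-2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{integral}]
(1) We may assume that $X$ is finite. Taking $x=y$ shows that $f\ge0$. Divide $X^k\subset\R^{kd}$ into at most $(k+1)^{|X|}$ classes, according to how often each point of $X$ occurs. On one class, $F=\sum_if(x_i)$ and $\sum_i\|x_i\|^2$ are constant. Its squared distances are thus even integers, at most $2F$. Proposition \ref{rank} gives
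\[
\Big(\sum_{x\in X}z^{f(x)}\Big)^k\le(k+1)^{|X|}\psi(z)^{kd}(1-z)^{-2}.
\]
Take $k$th roots and let $k\to\infty$. For the equality case, $a(2a-1)$ runs once through the triangular numbers as $a$ runs through $\Z$, and
\[
a(2a-1)+b(2b-1)-(a-b)^2=(a+b)(a+b-1)\ge0\qquad(a,b\in\Z).
\]

(2) A finite set with even squared distances has a translate in an integral lattice. So the upper bound is (1) with $f=s$. For the lower bound fix $0<\sigma'<\sigma$. Give $a\in\Z$ the probability $z^{a(2a-1)}/\psi(z)$, and choose $z$ so that $a(2a-1)$ has mean $\sigma'$. This is possible because the mean ranges over $(0,\infty)$. By the law of large numbers there are $e^{o(d)}(z^{-\sigma'}\psi(z))^d$ vectors $x\in\Z^d$ with $\sum_ix_i(2x_i-1)=\sigma'd+o(d)$. At least half of them have coordinate sums of the same parity, and their squared distances are even and at most $2\lfloor\sigma d\rfloor$. Finally let $\sigma'\to\sigma$.
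\end{proof}

\section{Discussions}

Several questions remain open.

(1) Is $\lim_{d\to\infty}M(d,\lfloor\sigma d\rfloor)^{1/d}=\min_zz^{-\sigma}\psi(z)$ for every $\sigma>0$? Theorem \ref{integral} proves this within the class of integral squared distances, and Theorem \ref{main} confirms it asymptotically as $\sigma\to\infty$.

(2) Does Theorem \ref{main} hold without the condition $s=d^{1+o(1)}$? We use that condition because Lemma \ref{simplices} and Theorem \ref{measure} locate distances only with relative precision $d^{-c}$.

(3) Must a nearly extremal set contain a large subset of a lattice? Our proof of Theorem \ref{main} uses only the density of the distances and gives no arithmetic information about them.

(4) Is $\Z^d$, up to isometry, the only case of equality in Theorem \ref{integral}(1)?

\end{document}
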